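\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.8cm,vmargin=2.5cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\lat}{\mathbb{L}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainA}{Statement (a)}
\newtheorem*{mainB}{Statement (b)}
\newtheorem*{mainC}{Statement (c)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}{Condition}
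\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Four-state Potts loops without integrability]{Conformal invariance of four-state Potts loops on non-integrable lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove universality of the scaling limit of the critical four-state Potts model. On every doubly periodic planar lattice with the symmetries of the square, the interface of the random cluster representation converges to SLE$(4)$, the nested loops converge to CLE$(4)$, and the height function converges to a Gaussian free field whose normalization does not depend on the lattice. The proof uses no self-duality, no star--triangle relation and no knowledge of the critical point.

As a consequence, the spin correlation exponent equals $1/4$ on all these lattices. The results extend to any weighted lattice with square or hexagonal mirror symmetry that satisfies box-crossing estimates.
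\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setup informally}

The \emph{$q$-state Potts model} gives each vertex of a graph one of $q$ colours and favours edges whose ends have the same colour. Its correlations are connection probabilities in the \emph{random cluster model}, a random subgraph weighted by a factor $q$ for each connected component. On a planar graph, a collection of disjoint loops separates the clusters of this subgraph from those of the dual subgraph.

Two things are expected of these loops at the critical point when $q\le4$. They should have a conformally invariant scaling limit, and this limit should depend on $q$ alone and not on the lattice. For the Ising model, $q=2$, both questions are accessible because the model has a fermionic structure on every planar graph. For $q=3$ and $q=4$, conformal invariance was established only recently, and only on lattices whose weights satisfy the star--triangle relation. Most lattices are not of this kind. On the square--octagon lattice with equal couplings, for instance, no exact solution is known and the critical point is known only numerically. This article answers both questions for $q=4$ on such lattices.

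\subsubsection{The role of the value $q=4$}

When $q=4$, every loop has weight $2$. Giving each loop an independent fair sign therefore produces a model with local, nonnegative weights on any planar graph. We use three properties of this model.

First, the signs satisfy the Lee--Yang theorem. This rules out a first order transition and leads to crossing estimates. Second, the model is reflection positive in every mirror line of the lattice. This takes the place of discrete holomorphicity. Third, the probability that a point lies on a given side of the interface is the mean of a sum of signs. This gives a martingale observable to which reflection positivity applies.

\subsection{The height function and the main results}

\subsubsection{The height function}

Regard the loops as contour lines. The \emph{height function} $h$ changes by $+1$ or $-1$ across each loop, according to the sign of the loop. The main step of the article is to show that the correlation functions of $h$ become harmonic as the mesh tends to zero, in arbitrarily rough simply connected domains.

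\subsubsection{Main result}

Call a doubly periodic planar lattice \emph{square-symmetric} if it is invariant under the translations of $\Z^2$, the reflections in the two axes and the rotation by $\pi/2$. The graph inside a unit cell may be arbitrarily complicated. Write $G_\Omega$ for the Dirichlet Green function of $\Omega$, normalized by $G_\Omega(z,w)\sim-\log|z-w|$.

\begin{theorem}\label{thm:main}
Let $\lat$ be a square-symmetric lattice, and consider the random cluster model on $\lat$ with $q=4$ and $p=p_c(\lat)$. Let $\Omega_\delta$ be discrete domains of mesh $\delta\to0$ that converge in the Carath\'eodory sense to a bounded simply connected domain $\Omega$.
\begin{enumerate}
\item[(a)] Under Dobrushin boundary conditions, the interface converges to SLE$(4)$.
\item[(b)] Under wired or free boundary conditions, the height function converges to the Gaussian free field with covariance $\pi^{-2}G_\Omega$.
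\item[(c)] Under wired or free boundary conditions, the nested loops converge to nested CLE$(4)$.
\end{enumerate}
\end{theorem}

The definitions and the modes of convergence are given in Section~\ref{sec:setup}. The theorem is a special case of the following one.

\begin{theorem}\label{thm:general}
The conclusions \textup{(a)--(c)} hold for $q=4$ on every weighted lattice that has mirror lines in at least three directions and satisfies the box-crossing estimate of Condition~\ref{cond:rsw}.
\end{theorem}

\begin{corollary}\label{cor:eta}
In the setting of either theorem, the critical four-state Potts spins satisfy
\[
\P(\sigma_x=\sigma_y)-\tfrac14=|x-y|^{-1/4+o(1)}\qquad\text{as }|x-y|\to\infty .
\]
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} has no unproved hypothesis. It covers, for example, the square--octagon and Union Jack lattices. Theorem~\ref{thm:general} also applies to the triangular and hexagonal lattices, where Condition~\ref{cond:rsw} is known \cite{DLM}. For the kagome lattice and for general weights the result is conditional, because the crossing theorem that we quote \cite{DT} is stated for square symmetry and constant $p$. In (a) we prove convergence of curves, while in (c) we prove Carath\'eodory convergence of the interiors of the loops. The method does not treat $q=3$.
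\end{remark}

\subsection{Previous results on conformal invariance and universality}

For the FK Ising model, conformal invariance of the observable, of the interface and of the loop ensemble was proved in \cite{Smi,CDHKS,KS1,KS2}, and universality in \cite{CS,Che}.

For $q=4$ on the square lattice, the full-plane height function was shown to converge in \cite{DKLM}, using integrability and a spectral representation. The exponents were derived in \cite{Chen}, and convergence in domains in \cite{ADHLM1,ADHLM2}. Convergence of square-lattice interfaces for all $1\le q\le4$ is given in \cite{OAI1}. The full-plane limit was transferred to isoradial graphs in \cite{HM}. All of these lattices are integrable.

Several of our tools have predecessors. Gaussian limits for non-integrable Lipschitz height functions on the triangular lattice were obtained from reflection positivity in \cite{OAI2}. Isotropy of two-point functions is derived from reflection positivity in \cite{Qiu}, among other places. The idea of carrying harmonicity from the plane to a domain by analytic continuation and the Cauchy--Schwarz inequality is from \cite{ADHLM1}, and resembles the Reeh--Schlieder theorem. We implement it differently, by grafting pieces of the domain into the plane. The identification of the field from its moments follows \cite{Ken}, and that of the loops through local sets follows \cite{DLQ,ADHLM2}.

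\subsection{Organization of the article}

Section~\ref{sec:setup} contains the definitions. In Section~\ref{sec:apriori} we prove box crossing at the critical point and derive a priori bounds. In Section~\ref{sec:obs} we show that the correlation functions are asymptotically harmonic along certain sequences of meshes, which we call massless. In Section~\ref{sec:char} we identify the limits along such sequences, and find that they all have the same normalization. In Section~\ref{sec:proof} this forces every sequence to be massless, which proves the theorems. Two auxiliary results are placed in appendices.

\section{The setup and more details of the main result}\label{sec:setup}

\subsection{Graphs and their symmetries}

A \emph{lattice} is a $3$-connected graph $\lat$, embedded in $\C$ in a locally finite way, together with edge weights $v_e>0$. The embedding and the weights are invariant under two independent translations. In Theorem~\ref{thm:main}, $v_e=p/(1-p)$ for all $e$.

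A \emph{mirror} is a line such that the reflection in it preserves the weighted lattice. We always assume that there are mirrors in at least three directions. After a rotation, their unit normals are then $e^{i\pi j/m}$, $j\in\Z$, for some $m\in\{3,4,6\}$. In particular there are vertical mirrors. Each direction carries a periodic family of mirrors, and the product of two parallel reflections is a translation normal to them.

Choose a point in each face and join it to the vertices of the face by disjoint arcs, called \emph{corners}, respecting the symmetries. The corners tile the plane by quadrilaterals. The quadrilateral of an edge $e=xy$ with adjacent faces $f,g$ has sides $xf,yf,yg,xg$. Its diagonals are $e$ and the dual edge $fg$. We write $A(z,r,R)$ for the annulus with centre $z$ and radii $r<R$.

\subsection{Random cluster model: loops, signs and heights}

On a finite planar graph, a configuration $\omega$ of open edges has probability proportional to
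\[
4^{\#\text{clusters}}\prod_{e\text{ open}}v_e ,\qquad\text{or equivalently to}\qquad 2^{\#\text{loops}}\prod_{e\text{ open}}\frac{v_e}2 .
\]
Here the loops run between the open clusters and the dual clusters, and each corner is crossed by exactly one loop. We write $\phi^0,\phi^1$ for the free and wired infinite-volume measures. We use the FKG inequality, the domain Markov property and the comparison of boundary conditions without comment; see \cite{DC}.

Give the loops independent fair signs, and let $s_c$ be the sign of the loop through the corner $c$. The law of $s$ is proportional to $\prod_eW_e(s)$, where
\begin{equation}\label{eq:W}
W_e(s)=\frac{v_e}2\,\ind\{s_{xf}=s_{yf},\ s_{xg}=s_{yg}\}+\ind\{s_{xf}=s_{xg},\ s_{yf}=s_{yg}\}.
\end{equation}
This is the six-vertex representation of \cite{BKW}. An edge that is forced to be open keeps only the first indicator.

The relation $h(f)-h(x)=s_{xf}$ defines the height function on vertices and faces up to a constant. On the scaled lattice $\delta\lat$, let $h(z)$ be the height of the vertex nearest to $z\in\C$. For a test function $u$, put $h(u)=\int hu$. If $u$ has mean zero, then $h(u)$ is a linear combination of the signs in a neighbourhood of the convex hull of $\supp u$.

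\subsection{Discrete domains and modes of convergence}

A \emph{discrete domain} is a simply connected domain whose boundary runs along diagonals of $\delta\lat$. Boundary points are understood as prime ends, so slits are allowed. The domain is \emph{wired} if its boundary is a primal path, and \emph{free} if it is a dual path. It is a \emph{Dobrushin domain} if its boundary consists of a primal path (the wired arc) and a dual path (the free arc), joined by two corners $a_\delta,b_\delta$. In each case we consider the random cluster measure inside the domain with these boundary conditions.

In a wired or free domain we set $h=0$ on the boundary. In a Dobrushin domain we give the interface $\gamma_\delta$ from $a_\delta$ to $b_\delta$ the sign $+1$, so that $h=0$ on the wired arc and $h=1$ on the free arc.

Domains are always uniformly bounded. Carath\'eodory convergence $\Omega_\delta\to\Omega$ means that conformal maps from the unit disc onto $\Omega_\delta$ converge locally uniformly to a conformal map onto $\Omega$. For Dobrushin domains we also require that the preimages of $a_\delta,b_\delta$ converge to the preimages of two distinct prime ends $a,b$. The three conclusions of the main theorem have the following meaning.

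\begin{mainA}
The image of $\gamma_\delta$ in the unit disc converges in law to SLE$(4)$, in the uniform metric on curves modulo reparametrization.
\end{mainA}

\begin{mainB}
For $u_1,\dots,u_k\in C_c(\Omega)$, the vector $(h(u_j))_j$ converges, in law and in all moments, to the centred Gaussian vector with covariances $\pi^{-2}\iint u_iG_\Omega u_j$.
\end{mainB}

\begin{mainC}
For $z_1,\dots,z_k\in\Omega$ and $n\ge1$, the interiors of the $n$ outermost loops surrounding each $z_j$ converge jointly in law to those of nested CLE$(4)$. The topology is that of Carath\'eodory convergence as seen from $z_j$.
\end{mainC}

\section{Crossing estimates and precompactness}\label{sec:apriori}

\subsection{Box crossing at the critical point}

\begin{condition}\label{cond:rsw}
There are $c,r_0>0$ such that the following holds for all $z\in\C$ and $r\ge r_0$. Under the free measure on $A(z,r/2,4r)$, an open circuit in $A(z,r,2r)$ surrounds $z$ with probability at least $c$. Under the wired measure the same is true for a dual circuit.
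\end{condition}

\begin{theorem}\label{thm:rsw}
Every square-symmetric lattice satisfies Condition~\ref{cond:rsw} at $q=4$, $p=p_c$.
\end{theorem}

We use the quadrichotomy of Duminil-Copin and Tassion \cite[Theorem 2 and its corollaries]{DT}. It says that on a square-symmetric lattice, for $q\ge1$ and $p=p_c$, one of two cases occurs.
\begin{itemize}
\item Crossing probabilities of rectangles of any fixed shape are bounded away from $0$ and $1$, uniformly in the scale and in boundary conditions imposed at a proportional distance.
\item Connection probabilities decay exponentially under $\phi^0$, and $\phi^0\ne\phi^1$.
\end{itemize}
They place a vertex at the origin. This holds for $\lat$ or for its dual, which suffices since the first case is self-dual. That case implies Condition~\ref{cond:rsw} by the FKG inequality. Theorem~\ref{thm:rsw} thus follows from the next proposition.

\begin{proposition}\label{prop:cont}
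Let $q=4$. If connection probabilities decay exponentially under $\phi^0$, then $\phi^0=\phi^1$.
\end{proposition}

\begin{proof}
Fix an edge $xy$ and an adjacent face $f$. A loop is determined by the open cluster and the dual cluster on its two sides. Hence the corners $xf$ and $yf$ lie on the same loop if and only if $x\lr y$. Put $\pi_i=\phi^i(x\lr y)$.

Let $\eps>0$. Mark the translates of these two corners under a sparse sublattice of periods. Let $\Lambda$ be a large box containing $M$ marked pairs. For a configuration in $\Lambda$, draw the loops with free boundary conditions and let $n_\ell$ be the number of marked corners on the loop $\ell$. If $X$ is the sum of the marked signs, then $\E[e^{tX}\mid\omega]=\prod_\ell\cosh(tn_\ell)$.

Corners on a common loop belong to a common open cluster. By exponential decay, we can therefore choose the sublattice so sparse that $\phi^0_\Lambda[X^2]\le2M(1+\pi_0+\eps)$ for all $\Lambda$. Lemma~\ref{lem:LY} gives
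\[
\phi^0_\Lambda\Big[\prod_\ell\cosh(tn_\ell)\Big]\le\exp\big(t^2M(1+\pi_0+\eps)\big).
\]
The restriction of $\phi^1$ to $\Lambda$ has density at most $4^{|\partial\Lambda|}$ with respect to $\phi^0_\Lambda$. By Jensen's inequality,
\[
\phi^1\Big[\sum_\ell\log\cosh(tn_\ell)\Big]\le|\partial\Lambda|\log4+t^2M(1+\pi_0+\eps).
\]
The function $\log\cosh$ is superadditive on $[0,\infty)$. So each marked pair contributes at least $\log\cosh2t$ to the sum if its corners are on one loop, and at least $2\log\cosh t$ otherwise. Dividing by $M$ and letting $\Lambda$ grow, we get
\[
\pi_1\log\cosh2t+2(1-\pi_1)\log\cosh t\le t^2(1+\pi_0+\eps).
\]
The left side is $t^2(1+\pi_1)+O(t^4)$. Letting $t\to0$ and then $\eps\to0$ gives $\pi_1\le\pi_0$.

By the Edwards--Sokal coupling and the uniqueness of the infinite cluster, the edge $e=xy$ is open under $\phi^i$ with probability $\frac{v_e}{1+v_e}\cdot\frac{1+3\pi_i}4$. Since $\phi^0\le\phi^1$, the two measures have the same edge marginals, and hence they coincide.
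\end{proof}

\subsection{Some consequences}

From now on we assume only Condition~\ref{cond:rsw}. It implies that $\phi^0=\phi^1$ and that all loops are finite. Constants never depend on $\delta$, and distances smaller than $\delta$ are to be read as $\delta$. The next lemma applies to any planar graph that agrees with $\delta\lat$ in the region concerned.

\begin{lemma}\label{lem:rsw}\
\begin{enumerate}
\item[(i)] \textup{(Screening.)} Let $V$ be an open subset of $A=A(z,r,R)$ such that $\partial V\cap A$ is empty or consists of open edges that are wired together. Given the edges outside $V$, a dual path crosses $A$ inside $V$ with probability at most $C(r/R)^c$. If $R\ge2r$, the number of loop segments crossing $A$ inside $V$ has uniform exponential tails. The dual statements hold for a free boundary.
\item[(ii)] \textup{(Mixing.)} Let $S$ be a compact subset of an open set $U$. Changing the graph or the boundary conditions outside $U$ changes the probability of any event depending on the edges in $S$ by at most a factor $C(S,U)$. If $S,U$ are concentric discs of radii $r<R$, the two measures can be coupled so that, with probability at least $1-C(r/R)^c$, they agree inside a common open circuit surrounding $S$.
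\end{enumerate}
\end{lemma}

\begin{proof}
These are standard consequences of box crossing \cite{DST,DC,KS3}, and we recall the reasons. By the FKG inequality, a circuit of either type follows any given macroscopic tube with probability bounded below, whatever happens outside the tube.

For (i), the configuration in $V$, extended by open edges, dominates the free measure on $A$. So each dyadic subannulus blocks dual paths with conditional probability bounded below. For the tail bound, reveal the crossing dual clusters in order around the annulus. The unexplored region is bordered by a bounded number of open paths, and wiring these together changes probabilities by a bounded factor. Thus each further crossing has conditional probability at most $1-c$.

For (ii), circuits between $S$ and $\partial U$ show that the wired and free measures on $U$ give comparable probabilities to monotone events in $S$. This applies in particular to the two constant configurations on $S$. The density on $S$ of any of the measures with respect to the free one is increasing, so it is bounded above and below. The coupling is the monotone one, in which the dual cluster of $\partial U$ in the free configuration is revealed first.
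\end{proof}

\subsection{Precompactness of the correlation functions}

Write $L(t)=1+\log_+t$. In a domain, let $d(z)$ be the distance from $z$ to the boundary and $N(z,w)$ the number of closed loops surrounding both $z$ and $w$.

\begin{lemma}\label{lem:moments}
Let $n\ge2$, and write $\|\cdot\|_n$ for the $L^n$ norm.
\begin{enumerate}
\item[(i)] If the graph agrees with $\delta\lat$ in $B(z,4r)$, and $u$ has mean zero and is supported in $B(z,r)$, then
\begin{equation}\label{eq:logbound}
\|h(u)\|_n^2\le C_n\iint|u(x)||u(y)|\,L\Big(\frac r{|x-y|}\Big)\,\de x\,\de y .
\end{equation}
\item[(ii)] In a wired or free domain, put $t=d(z)/|z-w|$. Then $\|N(z,w)\|_n\le C_nL(t)$, and $\|N(z,w)\|_n\le C_nt^{c_n}$ if $t\le1$. Moreover, the number of loops that surround $w$ and exactly one of $z,z'$ tends to $0$ in $L^n$ as $|z-z'|/\min(d(z),|z-w|)\to0$, uniformly in the domain.
\end{enumerate}
\end{lemma}

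\begin{proof}
A loop that surrounds $x$ and has diameter in $[\rho,2\rho]$ crosses one of a bounded number of fixed annuli of size comparable to $\rho$. By Lemma~\ref{lem:rsw}(i), the number of such loops has bounded moments. We sum this over dyadic $\rho$.

In (i), $h(u)=\sum_\ell\pm s_\ell\int_{\mathrm{int}\,\ell}u$, and only loops meeting $B(z,r)$ contribute. Among these, the loops of diameter at least $r$ cross one of boundedly many annuli of size comparable to $r$. So the number of contributing loops around both $x$ and $y$ has $L^n$ norm $O(L(r/|x-y|))$. Now apply Khintchine's inequality.

In (ii), every loop surrounding $z$ comes within distance $d(z)$ of $z$. So the sum over scales stops at $\rho\asymp d(z)$. For the last two claims, the loops in question must cross an annulus of large modulus around $z$, and Lemma~\ref{lem:rsw}(i) applies.
\end{proof}

For distinct points put $C_k^\delta(z_1,\dots,z_k)=\E[h(z_1)\cdots h(z_k)]$. In Dobrushin domains we only need $k=1,2$, and there
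\begin{equation}\label{eq:dob}
\begin{aligned}
C_1^\delta(z)&=\P(z\text{ is on the free side of }\gamma_\delta),\\
C_2^\delta(z,w)&=\P(z\text{ and }w\text{ are on the free side of }\gamma_\delta)+\E N(z,w).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:compact}
Let $\Omega_\delta\to\Omega$. Along a subsequence, the functions $C^\delta_k$ converge locally uniformly off the diagonals to continuous functions $C_k$. The functions $C_k^\delta$ and $C_k$ are bounded by a constant times
\[
\sum_{\text{pairings}}\ \prod_{\{i,j\}}L(1/|z_i-z_j|),
\]
and $C_1$ is bounded. In the wired and free cases, $C_k\to0$ when one variable tends to $\partial\Omega$. In the Dobrushin case, $C_1$ and $C_2$ tend to $0$ when a variable tends to the open wired arc, and $C_1\to1$ on the open free arc.
\end{lemma}

\begin{proof}
In a wired or free domain, $\E[\prod_jh(z_j)\mid\omega]$ counts the ways to assign to each $z_j$ a loop surrounding it so that each loop is used an even number of times. This number is at most $\sum_{\text{pairings}}\prod N(z_i,z_j)$. Lemma~\ref{lem:moments}(ii) and H\"older's inequality give the bound, the decay at the boundary and equicontinuity.

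In the Dobrushin case, condition on $\gamma_\delta$ to treat $N$. By Lemma~\ref{lem:rsw}(i), the interface is unlikely to pass near a given interior point. It is also unlikely to separate a point close to one of the arcs from that arc. Here Beurling's estimate ensures that the boundary near such a point is of a single type.
\end{proof}

\section{Asymptotically harmonic martingale observable}\label{sec:obs}

\subsection{Grafts and reflection positivity}

We need to modify the full plane lattice in bounded regions.

\begin{definition}
A \emph{graft} $P$ consists of three things:
\begin{itemize}
\item a \emph{hole}, which is a Jordan domain made of quadrilaterals of $\delta\lat$;
\item a finite planar weighted graph, drawn in the hole and attached to the vertices on its boundary, which replaces the edges in the hole (some of its edges may be forced open);
\item an \emph{insertion}, which is a function of the signs in the hole.
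\end{itemize}
We write $P^\circ$ for the same graft with insertion $1$.
\end{definition}

For example, if $u$ has mean zero, then $h(u)$ is a graft that leaves the graph unchanged. For grafts with disjoint holes, define
\[
\langle P_1\cdots P_n\rangle=\lim_\Lambda\frac{Z_\Lambda(P_1,\dots,P_n)}{Z_\Lambda}.
\]
Here $\Lambda$ runs through wired domains exhausting the plane, and $Z_\Lambda=\sum_s\prod_eW_e(s)$. The numerator is the same sum on the modified graph, with the insertions as additional factors.

The ratio is the expectation of a bounded function of the way in which the loop segments outside the holes pair the corners on their boundaries. The bound does not depend on the positions of the holes. Since loops are finite, the limit exists and is invariant under the symmetries of the lattice. We extend $\langle\cdot\rangle$ linearly.

\begin{lemma}\label{lem:rp}
Let $\theta$ be the reflection in a mirror of $\delta\lat$. Let $F,F'$ be real linear combinations of products of grafts lying on one side of the mirror. Then $\|F\|^2:=\langle\theta F\cdot F\rangle\ge0$. If $\tau$ is a period normal to the mirror and pointing to that side, then
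\begin{equation}\label{eq:spectral}
\langle\theta F\cdot\tau^{2j}F'\rangle=\int_{[0,1]}\lambda^j\,\mu(\de\lambda),\qquad j\ge0,
\end{equation}
for a signed measure $\mu$ of total variation at most $\|F\|\|F'\|$.
\end{lemma}

\begin{proof}
Take $\Lambda$ symmetric. A corner that meets the mirror in its interior lies on the mirror, and its sign is shared by the two halves. A quadrilateral whose interior meets the mirror is symmetric, and is cut along one of its diagonals. View \eqref{eq:W} as a kernel in the two signs on one side and the two signs on the other. For either diagonal, this kernel is a positive combination of the identity and a positive kernel of rank one. This proves $\|F\|^2\ge0$.

The translation $\tau$ is symmetric for this inner product, and $\langle\theta F\cdot\tau^jF\rangle$ is bounded in $j$. Iterating the Cauchy--Schwarz inequality shows that $\tau$ is a contraction. Then \eqref{eq:spectral} is the spectral theorem for $\tau^2$.
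\end{proof}

We consider sequences of grafts, indexed by $\delta$, whose holes converge to closed Jordan domains. Call such a sequence \emph{tame} if its insertion is a product of a bounded number of factors of the following two kinds:
\begin{itemize}
\item $1+s_c$ for a corner $c$;
\item $h(u)$ for a fixed $u$ of mean zero, supported in a disc such that the graph is a copy of $\delta\lat$ in the concentric disc four times as large.
\end{itemize}
Put $\hat P=P/\langle P^\circ\rangle$.

\begin{lemma}\label{lem:tame}
Let $P_1,\dots,P_n$ be tame, with disjoint limiting holes. Then $\langle\hat P_1\cdots\hat P_n\rangle$ equals the expectation of the product of the insertions on the modified graph, times a factor that is bounded above and below. In particular it is bounded.
\end{lemma}

\begin{proof}
Choose a circuit of edges that separates the first hole from the others and stays at a macroscopic distance from all of them. Let $\mathcal A$ be the event that all its edges are open. On $\mathcal A$, the partition function is the product of an inside factor and an outside factor. By Lemma~\ref{lem:rsw}(ii), the probability of $\mathcal A$ is the same up to a bounded factor, whichever holes carry their grafts. Hence
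\[
\langle P_1^\circ P_2^\circ\cdots P_n^\circ\rangle\asymp\langle P_1^\circ\rangle\langle P_2^\circ\cdots P_n^\circ\rangle .
\]
Induction gives the first claim, and \eqref{eq:logbound} gives the second.
\end{proof}

\subsection{Scaling limits of the full-plane covariance}

By \eqref{eq:logbound}, every sequence of meshes has a subsequence along which the full-plane covariance $\E[h(u)h(u')]$ converges for all test functions of mean zero. Call the limit $\mathcal C(u,u')$. It is translation invariant and satisfies \eqref{eq:logbound}.

\begin{proposition}\label{prop:plane}
For each such limit there is a bounded nondecreasing function $g\ge0$ with
\[
\mathcal C(u,u)=\int|\hat u(k)|^2\,g(|k|)\,\frac{\de k}{2\pi|k|^2},\qquad\text{where }\hat u(k)=\int u(x)e^{-ik\cdot x}\,\de x .
\]
\end{proposition}

\begin{proof}
By the spectral theorem for fields with stationary increments \cite{GV}, $\mathcal C(u,u)$ is the sum of $\int|\hat u|^2\,\de\Sigma$, for a positive measure $\Sigma$ on $\R^2\setminus\{0\}$, and a nonnegative quadratic form in $\nabla\hat u(0)$. The bound \eqref{eq:logbound} is scale invariant. So the quadratic form vanishes, and $\Sigma\{r\le|k|\le2r\}\le C$ for all $r$.

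Use coordinates in which the first axis is normal to a mirror. Choose $\psi\in C_c^\infty(\R)$ of mean zero with $\hat\psi\ne0$ away from $0$. The logarithm is integrable along lines. So \eqref{eq:logbound}, applied to approximations of $\delta_0(x_1)\psi(x_2)$, shows that the function
\[
c(t,y)=\int e^{itk_1+iyk_2}|\hat\psi(k_2)|^2\,\Sigma(\de k)
\]
is finite, bounded and continuous. It is even in $t$.

By Lemma~\ref{lem:rp}, the matrices $\big(c(t_i+t_j,y_j-y_i)\big)_{i,j}$ with $t_i>0$ are positive semidefinite. The theorems of Widder and Bochner then give $c(t,y)=\int e^{-E|t|+iyk_2}\mu(\de E,\de k_2)$ for a positive measure $\mu$ on $[0,\infty)\times\R$. Fourier inversion yields
\begin{equation}\label{eq:KL}
\Sigma(\de k_1,\de k_2)=\de k_1\int_E\frac{\nu(\de E,\de k_2)}{k_1^2+E^2}\qquad\text{on }\{k_1k_2\ne0\},
\end{equation}
where $\nu=E\mu/(\pi|\hat\psi|^2)\ge0$. The same holds in the coordinates rotated by $\pi/m$. Lemma~\ref{lem:iso} finishes the proof.
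\end{proof}

\begin{definition}
A sequence of meshes is \emph{massless with constant $K$} if the covariance converges along it and $g\equiv K$. Equivalently, $\mathcal C(u,u')=-K\iint u(x)u'(y)\log|x-y|\,\de x\,\de y$.
\end{definition}

We allow $K=0$ for the moment. Until Section~\ref{sec:proof}, all limits are taken along a massless sequence.

\subsection{Moving the grafts}

Let $\varphi$ be smooth and supported in a disc, and put $O=h(\Delta\varphi)$. Suppose that the mirrors $\theta$ of $\delta\lat$ converge to a line that avoids this disc. Then
\begin{equation}\label{eq:null}
\langle\theta O\cdot O\rangle\to2\pi K\int(-\Delta\varphi)\,(\varphi\circ\theta)=0 .
\end{equation}
So $O$ is asymptotically uncorrelated with everything on the other side of a mirror. The next lemma extends this to grafts that surround $O$.

Call a product of normalized tame grafts with disjoint limiting holes a \emph{block}. Call a line \emph{admissible} if it is parallel to a mirror.

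\begin{lemma}\label{lem:move}
Let $F_1,\dots,F_n$ be blocks. Suppose that for each $j$ an admissible line strictly separates the limiting holes of $F_j$ from those of $F_{j+1},\dots,F_n$ and $O$. Then $\langle F_1\cdots F_nO\rangle\to0$.
\end{lemma}

\begin{proof}
For $n=1$ this follows from the Cauchy--Schwarz inequality, Lemma~\ref{lem:tame} and \eqref{eq:null}.

Let $n\ge2$, assume the claim for $n-1$, and put $Y=F_2\cdots F_nO$. For $x\in\C$, write $F_1+x$ for $F_1$ translated by periods of $\delta\lat$ that converge to $x$. Call $x$ \emph{null} if $\langle(F_1+x)Y\rangle\to0$ for every such choice of periods. We must show that $0$ is null. Let $e$ and $e'$ be the unit normals of the lines belonging to $F_1$ and $F_2$, pointing towards these blocks. We use two facts.

\smallskip
\emph{(1) If $x\cdot e'$ is large, then $x$ is null.} Indeed, $(F_1+x)F_2$ is then a single block lying beyond the line of $F_2$, and the induction hypothesis applies.

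\smallskip
\emph{(2) Suppose that an admissible line strictly separates $F_1+x$ from $Y$, and that its unit normal $\nu$ points towards $F_1+x$. If $x+t\nu$ is null for all large $t$, then $x$ is null.}

To see this, choose $\eps>0$ such that $F_1+x-\eps\nu$ is still separated from $Y$ by the line. Apply \eqref{eq:spectral} with a mirror close to that line. It shows that $t\mapsto\langle(F_1+x+t\nu)Y\rangle$, on a grid of spacing $O(\delta)$, is the restriction of a holomorphic function on $\{\real t>-\eps/2\}$. By Lemma~\ref{lem:tame}, these functions are bounded uniformly in $\delta$. Any locally uniform limit of them vanishes for large real $t$, and hence identically. By Montel's theorem their values at $t=0$ tend to zero.

\smallskip
Consecutive mirror normals make the angle $\pi/m<\pi/2$. So there are mirror normals $\nu_0=e,\nu_1,\dots,\nu_r=e'$ with $\nu_{i}\cdot\nu_{i+1}>0$. Put $x_i=t_0\nu_0+\dots+t_i\nu_i$, where each $t_i$ is large enough in terms of the previous ones. By (1), $x_r$ is null. For $i<r$, the block $F_1+x_i$ is separated from $Y$ by a line with normal $\nu_{i+1}$. Applying (2) repeatedly, we find that $x_{r-1},\dots,x_0$ are null, and finally that $0$ is null.
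\end{proof}

\subsection{Harmonicity in a domain}

\begin{proposition}\label{prop:harm}
Along a massless sequence, every limit $C_k$ in Lemma~\ref{lem:compact} is harmonic in each variable off the diagonals.
\end{proposition}

\begin{proof}
Fix distinct points $z_1,\dots,z_k\in\Omega$. Take a small rectangle $R\subset\Omega$ centred at $z_1$, with sides parallel to the axes and ten times as high as it is wide. Prolong its two vertical sides in both directions until they first meet $\partial\Omega$, at points $p_1,\dots,p_4$. We choose the width so that $R$ and the prolonged sides avoid $z_2,\dots,z_k$. In the Dobrushin case we also require that none of the four segments ends at $a$ or $b$. This excludes at most two widths, since a prime end has at most one accessible point.

Let $\varphi$ be supported in a small disc about $z_1$. For $j\ge2$ let $u_j$ have mean zero and be supported in a small disc about $z_j$. Put $I=h(\Delta\varphi)\prod_{j\ge2}h(u_j)$. The main claim is that
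\begin{equation}\label{eq:claim}
\E_{\Omega_\delta}[I]\to0 .
\end{equation}

\emph{Step 1: cutting the domain.} Take $\rho$ small, then $w\ll\rho$, and then $\delta$ small. Let $\sigma_i$ be the cross-cut of $\Omega_\delta$ that lies on the circle $|z-p_i|=\rho$ and meets the $i$th segment. Let $\Omega'$ be the part of $\Omega_\delta$ on the same side of all four cross-cuts as $z_1$.

Consider the component of $\Omega_\delta\cap B(p_i,\sqrt\rho)$ that contains $\sigma_i$, together with everything it cuts off from $z_1$. By Beurling's estimate, the image of this set in the unit disc is small and lies near the endpoint of the image of the segment. So this set is away from $a_\delta$, $b_\delta$ and the supports of the test functions, and the boundary in it is entirely wired or entirely free. We call $\sigma_i$ \emph{wired} or \emph{free} accordingly.

Let $T$ be the union of $R$ and the $w$-neighbourhoods of the prolonged sides, cut off at the $\sigma_i$. It has the shape of a letter H, and it lies in $\Omega_\delta$. The set $\Omega'\setminus T$ consists of four simply connected pieces $D_1,\dots,D_4$, namely the left, right, top and bottom ones. They are attached to $T$ along four disjoint arcs $\alpha_1,\dots,\alpha_4$ of $\partial T$.

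\smallskip
\emph{Step 2: grafting the pieces into the plane.} In $\delta\lat$, cut the edges that cross $\alpha_j$. Attach their ends in $T$ instead to a copy of the graph in $D_j$, with the edges of the wired boundary forced open. This copy can be drawn without crossings in the $w/2$-neighbourhood of $\alpha_j$, which we take as the hole of a graft $P_j$. The insertion of $P_j$ is the product of those $h(u_i)$ whose test function is supported in $D_j$. In the Dobrushin case we also insert $1+s_{a_\delta}$ in the piece that contains $a_\delta$. This conditions the loop through $a_\delta$ to have sign $+1$. The four grafts are tame.

The line through the left side of $R$ separates $P_1$ from the other grafts and from $O=h(\Delta\varphi)$. The line through the right side does the same for $P_2$. Since $R$ is tall, $P_3$ is separated from $P_4$ and $O$ by a line with normal $i$ if $m$ is even, or $e^{i\pi/3}$ if $m=3$. A parallel line separates $P_4$ from $O$. Lemmas~\ref{lem:move} and~\ref{lem:tame} now give
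\begin{equation}\label{eq:grafted}
\tilde\E[I]\to0\qquad\text{for fixed $\rho$ and $w$}.
\end{equation}
Here $\tilde\E$ refers to the grafted graph, with the conditioning on $s_{a_\delta}$ in the Dobrushin case.

\smallskip
\emph{Step 3: comparison with the domain.} Both $\Omega_\delta$ and the grafted graph contain $\Omega'$, and in both it communicates with the rest only through the $\sigma_i$. So on $\Omega'$ both measures are mixtures of boundary conditions that lie between the minimal and the maximal one on $\bigcup_i\sigma_i$.

Couple all these measures monotonically, revealing edges in the following order. From each wired $\sigma_i$, reveal its dual cluster in the minimal configuration. From each free $\sigma_i$, reveal its open cluster in the maximal configuration. By Lemma~\ref{lem:rsw}(i), with probability $1-O(\rho^c)$ each of these clusters stays in $B(p_i,\sqrt\rho)$. To apply that lemma to the minimal configuration, note that the wired boundary of $\Omega'$ has a bounded number of pieces. Wiring them together changes probabilities only by a bounded factor.

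On this event, each wired $\sigma_i$ is shielded by an open cross-cut and each free $\sigma_i$ by a dual cross-cut, and these are common to all configurations. What remains is a discrete domain of the same kind as $\Omega_\delta$, with the same marked corners. The configurations agree in it, the signs can be chosen to agree as well, and $I$ takes the same value. By \eqref{eq:logbound}, the second moments of $I$ are bounded independently of $\rho$ and $w$. Hence $|\E_{\Omega_\delta}[I]-\tilde\E[I]|=O(\rho^{c/2})$. Together with \eqref{eq:grafted}, this proves \eqref{eq:claim}.

\smallskip
\emph{Step 4: integration.} By \eqref{eq:claim}, $\Delta_{z_1}\nabla_{z_2}\cdots\nabla_{z_k}C_k=0$ off the diagonals, in the sense of distributions. Let $\varphi$ be supported in a small disc $B$, and put
\[
f(z_2,\dots,z_k)=\int C_k(z,z_2,\dots,z_k)\Delta\varphi(z)\,\de z .
\]
Join $z_2,\dots,z_k$ to the boundary by disjoint paths avoiding $B$. In the Dobrushin case, end on the wired arc. The mixed difference of $f$ along initial segments of these paths vanishes. Let the endpoints tend to the boundary, one after another. By Lemma~\ref{lem:compact}, only the term $f(z_2,\dots,z_k)$ survives, so $f=0$. Weyl's lemma finishes the proof.
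\end{proof}

\section{Characterization of the scaling limit}\label{sec:char}

Throughout this section, the sequence of meshes is massless with constant $K$.

\subsection{The martingale characterization of the interface}

\begin{proposition}\label{prop:sle}
Statement \textup{(a)} holds along the sequence.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compact} and Proposition~\ref{prop:harm}, $C_1^\delta(z)$ converges to the harmonic measure $H(z)$ of the free arc. By compactness of the Carath\'eodory topology, the error tends to zero uniformly over all Dobrushin domains in which $d(z)$ and the harmonic measures of both arcs are bounded below.

Stop the interface at any stopping time. A component of an annulus in the slit domain that does not separate the tip from $b_\delta$ has boundary of a single type. By Lemma~\ref{lem:rsw}(i), if the annulus has large modulus, then the interface crosses such a component with conditional probability less than $1/2$. This is Condition G of Kemppainen and Smirnov \cite{KS3}. Their theorem, also stated as \cite[Theorem 3]{CDHKS}, says that the curves and their Loewner driving functions are then jointly tight, and that each limit curve is generated by the limit driving function.

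Consider such a limit in the upper half-plane, with Loewner maps $g_t$ and driving function $W_t$. By \eqref{eq:dob}, the value $C_1^\delta(z)$ in the slit domain is a bounded martingale of the exploration. Stop when $t$ or $|W_t|$ reaches a level $M$, and take $z$ with large imaginary part. Passing to the limit, we find that
\[
\arg(g_t(z)-W_t)=\operatorname{Im}\Big(\log z-\frac{W_t}z-\frac{W_t^2-4t}{2z^2}+O_M(|z|^{-3})\Big)
\]
is a martingale. Hence $W_t$ and $W_t^2-4t$ are local martingales. By L\'evy's theorem, $W$ is twice a standard Brownian motion. This is the characterization of SLE$(4)$ used in \cite{SS1}.
\end{proof}

\subsection{Characterization of the height function}

\begin{proposition}\label{prop:gff}
In wired or free domains, $C_k^\delta$ converges to $\sum_{\text{pairings}}\prod KG_\Omega(z_i,z_j)$. Thus statement \textup{(b)} holds along the sequence with $K$ in place of $\pi^{-2}$.
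\end{proposition}

\begin{proof}
Odd correlations vanish by symmetry, so let $k$ be even. As a function of $z_1$, a limit $C_k$ is harmonic off $z_2,\dots,z_k$. It grows at most logarithmically at these points and vanishes at the boundary. Hence
\[
C_k(z_1,\dots,z_k)=\sum_{j\ge2}c_j(z_2,\dots,z_k)\,G_\Omega(z_1,z_j).
\]
The coefficients $c_j$ are continuous, since they can be recovered from circle averages of $C_k$. By symmetry and induction, it suffices to prove that $c_2=KC_{k-2}(z_3,\dots,z_k)$, where $C_0=1$.

Fix $z_0\in\Omega$ and a test function $u\ne0$ of mean zero. Put $u^r=r^{-2}u((\cdot-z_0)/r)$ and $J=-\iint u(x)u(y)\log|x-y|>0$. Let $Y=\prod_{j\ge3}h(u_j)$, where the $u_j$ have disjoint supports away from $z_0$. The formula for $C_k$ gives
\[
\lim_{r\to0}\lim_{\delta\to0}\E[h(u^r)^2Y]=J\int c_2(z_0,z_3,\dots,z_k)\prod_{j\ge3}u_j(z_j)\,\de z_j .
\]

We compute this limit in a second way. With probability $1-O(r^c)$ there is an open circuit in $A(z_0,r^{1/2},r^{1/4})$. Condition on the outermost one and on everything outside it, including the signs. This determines $Y$. By Lemma~\ref{lem:rsw}(ii) and \eqref{eq:logbound}, the conditional mean of $h(u^r)^2$ is within $O(r^c)$ of its full-plane mean, which tends to $KJ$ as $\delta\to0$. All moments involved are bounded. So the double limit equals $KJ\lim_\delta\E[Y]$, which identifies $c_2$.

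Convergence of the moments of $h(u_j)$ for general test functions follows by dominated convergence, using Lemma~\ref{lem:compact}. Gaussian laws are determined by their moments.
\end{proof}

\subsection{Value of the constant \texorpdfstring{$K$}{K}}

\begin{proposition}\label{prop:K}
$K=\pi^{-2}$.
\end{proposition}

\begin{proof}
Consider Dobrushin domains converging to a disc $\Omega$. By Proposition~\ref{prop:sle}, the interface converges to an SLE$(4)$ curve $\gamma$, which is simple. Given $\gamma_\delta$, the rest of the domain splits into wired and free domains. The one containing a given point converges to the corresponding component of $\Omega\setminus\gamma$. By Proposition~\ref{prop:gff} and Lemma~\ref{lem:moments}(ii),
\[
\E N(z,w)\to K\,\E G_{\Omega\setminus\gamma}(z,w).
\]

Let $H_t$ be the harmonic measure of the free side in the slit domain $\Omega_t=\Omega\setminus\gamma[0,t]$. It\^o's formula shows that $H_t(z)H_t(w)+\pi^{-2}G_{\Omega_t}(z,w)$ is a bounded martingale \cite{SS2}. Therefore
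\begin{equation}\label{eq:ito}
\P(z,w\text{ on the free side of }\gamma)=H(z)H(w)+\pi^{-2}D(z,w),
\end{equation}
where $D=G_\Omega-\E G_{\Omega\setminus\gamma}$. Substituting in \eqref{eq:dob} gives
\[
C_2(z,w)=H(z)H(w)+KG_\Omega(z,w)+(\pi^{-2}-K)\,D(z,w).
\]

By Proposition~\ref{prop:harm}, $C_2(\cdot,w)$ is harmonic off $w$. If $K\ne\pi^{-2}$, then so is $D(\cdot,w)$. This function is bounded by \eqref{eq:ito}, and it vanishes at the boundary because $0\le D\le G_\Omega$. Hence it is zero. This is false, since $\gamma$ separates $z$ from $w$ with positive probability.
\end{proof}

\subsection{Recovering the loops from the height function}

We use the following theorem. The coupling is due to Miller and Sheffield, and its uniqueness to Aru, Sep\'ulveda and Werner \cite{ASW}; see also \cite[Section 5.6]{WP}.

\begin{theorem}\label{thm:asw}
Let $\Phi$ be a Gaussian free field in $\Omega$ with covariance $\pi^{-2}G_\Omega$. Let $A$ be a random relatively closed subset of $\Omega$ of zero area, with $A\cup\partial\Omega$ connected. Let $h_A$ be a random function equal to $1$ or $-1$ on each component of $\Omega\setminus A$. Suppose that, given $(A,h_A)$, the field $\Phi-h_A$ is a Gaussian free field with covariance $\pi^{-2}G_{\Omega\setminus A}$. Then the components of $\Omega\setminus A$ are the interiors of the loops of a CLE$(4)$, and the values of $h_A$ on them are independent fair signs.
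\end{theorem}

\begin{proposition}\label{prop:cle}
Statement \textup{(c)} holds along the sequence.
\end{proposition}

\begin{proof}
Let $\eps_\delta(z)=\pm1$ be the height just inside the outermost loop surrounding $z$. The diagonals along the inner side of this loop bound a family of discrete domains. Let $U_\delta(z)$ be the one containing $z$. It has the same Carath\'eodory limits as the interior of the loop, since the two differ only in a collar and beyond necks of width $O(\delta)$. By Lemma~\ref{lem:rsw}(i), $U_\delta(z)$ contains $B(z,r)$ with probability $1-O(r^c)$.

Pass to a subsequence and use Skorokhod's theorem. We may then assume that $(U_\delta(z),\eps_\delta(z))$ converges almost surely to some $(U(z),\eps(z))$ for all $z$ in a countable dense set, which includes the given points. Two limit domains are equal or disjoint. They are simply connected and cover almost all of $\Omega$. Let $A$ be the complement of their union, and put $h_A=\eps(z)$ on $U(z)$. Then $A$ has zero area and $A\cup\partial\Omega$ is connected.

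Define $\Phi$ as $h_A$ plus a conditionally independent Gaussian free field with covariance $\pi^{-2}G_{\Omega\setminus A}$. We claim that the conditional correlation functions of $h$, given the outermost loops and their signs, converge almost everywhere to those of $\Phi$ given $(A,h_A)$.

Indeed, under this conditioning $h-\eps_\delta$ is a sum of independent height functions in the domains $U_\delta(z)$. For points in a single limit domain, Propositions~\ref{prop:gff} and~\ref{prop:K} apply. Points in different limit domains either lie in different discrete domains, or are separated within one by a cross-cut whose diameter tends to zero. In the second case, reveal the clusters of the type opposite to the boundary that meet this cross-cut. By Lemma~\ref{lem:rsw}(i), with probability tending to one they stay in a ball whose radius tends to zero. Their removal leaves the points in independent discrete domains with unchanged Carath\'eodory limits. The exceptional event contributes $o(1)$ by Lemma~\ref{lem:moments}(ii). This proves the claim.

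The bound in Lemma~\ref{lem:compact} allows us to integrate the claim. So the moments of $\Phi$ are the limits of the moments of $h$. By Proposition~\ref{prop:gff}, $\Phi$ is a Gaussian free field in $\Omega$ with covariance $\pi^{-2}G_\Omega$. Theorem~\ref{thm:asw} now identifies the domains $U(z)$ with the interiors of CLE$(4)$ loops.

Finally, the probability that $z$ and $z'$ have the same outermost discrete loop is $\E[\eps_\delta(z)\eps_\delta(z')]$. It tends to $\E[\eps(z)\eps(z')]=\P(U(z)=U(z'))$. So, with probability tending to one, distinct limit domains come from distinct discrete loops. The configurations inside distinct loops are conditionally independent. Repeating the argument in each $U_\delta(z_j)$ gives the following generations.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:general}}\label{sec:proof}

Assume Condition~\ref{cond:rsw}. Take any sequence of meshes $\delta_n\to0$ along which the full-plane covariance converges. Let $g$ be the bounded nondecreasing function given by Proposition~\ref{prop:plane}.

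For $\lambda>0$, the covariance also converges along $\lambda\delta_n$, and the corresponding function is $g(\lambda\,\cdot)$. As $\lambda\to0$ and as $\lambda\to\infty$, these covariances converge to those with the constant functions $g(0+)$ and $g(\infty)$. A diagonal argument therefore produces two massless sequences, with constants $g(0+)$ and $g(\infty)$. By Proposition~\ref{prop:K}, both constants equal $\pi^{-2}$. Since $g$ is monotone, $g\equiv\pi^{-2}$.

Thus every sequence of meshes tending to zero is massless with constant $\pi^{-2}$. Propositions~\ref{prop:sle}, \ref{prop:gff} and~\ref{prop:cle} give statements (a), (b) and (c). This proves Theorem~\ref{thm:general}. Together with Theorem~\ref{thm:rsw}, it proves Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:eta}]
Let $\pi(r,R)$ be the full-plane probability of an open crossing of $A(0,r,R)$. Condition~\ref{cond:rsw} and Lemma~\ref{lem:rsw}(ii) give the usual relations
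\[
\pi(r,R)\asymp\pi(r,\rho)\,\pi(\rho,R),\qquad\phi(x\lr y)\asymp\pi(1,|x-y|)^2 .
\]
They also show that $\pi(\eps R,R)$ is comparable to the probability that $B(0,\eps R)$ is connected to the boundary of the wired disc of radius $R$.

This last event says that the outermost loop around $0$ does not surround $B(0,\eps R)$. By Koebe's theorem, it is determined by the conformal radius of that loop, up to a factor $4$ in $\eps$. For CLE$(4)$ in the unit disc, this conformal radius is less than $\eps$ with probability of order $\eps^{1/8}$ \cite{SSW}. So statement (c) gives $\pi(\eps R,R)\asymp\eps^{1/8}$ for all $R\ge R_0(\eps)$, with constants independent of $\eps$.

Multiplying over scales and then letting $\eps\to0$, we get $\pi(1,R)=R^{-1/8+o(1)}$. The corollary follows from $\P(\sigma_x=\sigma_y)-\frac14=\frac34\phi(x\lr y)$.
\end{proof}

\appendix

\section{A Lee--Yang theorem for the signs}

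The first claim below is a form of the Lee--Yang theorem for the Heisenberg model \cite{Asa,SF}. The second is an inequality of Newman \cite{New}.

\begin{lemma}\label{lem:LY}
Consider the signs on a finite connected planar graph with free boundary conditions and arbitrary positive weights. Let $X$ be the sum of the signs over any set of corners. Then $t\mapsto\E e^{tX}$ has only purely imaginary zeros, and $\E e^{tX}\le\exp(t^2\,\E X^2/2)$ for real $t$.
\end{lemma}

\begin{proof}
Give the four corners of an edge separate variables $z_1,\dots,z_4$, in cyclic order. The generating polynomial of \eqref{eq:W} is
\[
\tfrac{v_e}2(1+z_1z_2)(1+z_3z_4)+(1+z_1z_4)(1+z_2z_3).
\]
We show that it has no zeros when all $|z_j|<1$. Put $w_1=z_1$, $w_3=z_3$, $w_2=-1/z_2$ and $w_4=-1/z_4$. The ratio of the two products is the cross-ratio
\[
\frac{(w_1-w_2)(w_3-w_4)}{(w_1-w_4)(w_3-w_2)} .
\]
If it were negative, the points $w_1,w_2,w_3,w_4$ would lie on a circle in this cyclic order. They are alternately inside and outside the unit circle, so the two circles would meet in four points. This is impossible.

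Multiply these polynomials over all edges. Each corner now has two variables $z',z''$. The Asano contraction
\[
A+Bz'+Cz''+Dz'z''\ \mapsto\ A+Dz
\]
preserves the absence of zeros in the unit polydisc, because setting $z'=z''$ shows that $|D|\le|A|$. After all contractions we obtain $\sum_s\prod_eW_e(s)\prod_cz_c^{(1+s_c)/2}$.

Set $z_c=e^{2t}$ on the chosen corners and let $z_c\to1$ on the others. By Hurwitz's theorem, $\E e^{tX}\ne0$ for $\real t<0$. By symmetry the same holds for $\real t>0$. The function is even and of exponential type, so Hadamard's theorem gives $\E e^{tX}=\prod_j(1+t^2/a_j^2)$ with real $a_j$. Here $\sum_ja_j^{-2}=\E X^2/2$, and the bound follows from $1+x\le e^x$.
\end{proof}

\section{An auxiliary result on spectral measures}

\begin{lemma}\label{lem:iso}
Let $\Sigma$ be a positive measure on $\R^2\setminus\{0\}$ with $\Sigma\{r\le|k|\le2r\}\le C$ for all $r$. Suppose that it has the form \eqref{eq:KL}, with $\nu\ge0$, in two orthonormal coordinate systems that have no axis in common. Then $\Sigma(\de k)=g(|k|)\,\de k/(2\pi|k|^2)$ for a bounded nondecreasing function $g$.
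\end{lemma}

\begin{proof}
Work in one of the two systems. Applying \eqref{eq:KL} to the square $[r,2r]^2$ gives
\begin{equation}\label{eq:nubound}
\int_{r\le k_2\le2r}\frac{k_2\,\nu(\de E,\de k_2)}{k_2^2+E^2}\le C'\qquad\text{for all }r>0 .
\end{equation}
Fix $x_0\in\R$ and put $\chi(x)=e^{-(x-x_0)^2}$. Consider the image of the finite measure $\chi(\log|k|)\Sigma(\de k)$ under $k\mapsto\vartheta=\arg k$. Substituting $k_1=k_2\cot\vartheta$, we see that on $(0,\pi/2)$ it has the density
\[
D(\vartheta)=\int_{k_2>0}\chi(\log k_2-\log\sin\vartheta)\,\frac{k_2\,\nu(\de E,\de k_2)}{k_2^2\cos^2\vartheta+E^2\sin^2\vartheta}.
\]

Now let $\vartheta=\alpha+i\beta$ with $0<\alpha<\pi/2$ and $\beta\in\R$. The denominator equals $\frac12\sin2\vartheta\,(k_2^2\cot\vartheta+E^2\tan\vartheta)$, and
\[
|\sin2\vartheta|\ge\sin2\alpha\,\cosh2\beta,\qquad\min(\real\cot\vartheta,\ \real\tan\vartheta)\ge\frac{\sin2\alpha}{2\cosh2\beta}.
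\]
So its modulus is at least $\frac14\sin^22\alpha\,(k_2^2+E^2)$. Moreover $\real\sin\vartheta>0$, so $\log\sin\vartheta$ has imaginary part in $(-\pi/2,\pi/2)$. The factor $\chi$ is therefore bounded by $e^{\pi^2/4}$ times a real Gaussian in $\log k_2$. By \eqref{eq:nubound}, $D$ is holomorphic in the strip $0<\real\vartheta<\pi/2$ and bounded on each closed substrip.

The same argument applies to every quadrant of both systems. These eight open quadrants cover all directions. Hence the image measure has a density that extends to a bounded entire function. By Liouville's theorem it is constant. This holds for all $x_0$, and the Fourier transform of a Gaussian has no zeros. It follows that $\Sigma$ is rotation invariant, say $\Sigma=\varrho(\de r)\,\de\vartheta$.

By \eqref{eq:KL}, the measure $\eps^{-1}\Sigma(\de k_1\times(0,\eps))$ on $k_1>0$ has a density whose product with $k_1^2$ is nondecreasing. As $\eps\to0$, these measures converge vaguely to $\varrho(\de r)/r$. So $\varrho(\de r)=g(r)\,\de r/(2\pi r)$ with $g$ nondecreasing. The bound on annuli shows that $g$ is bounded.
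\end{proof}

\begin{thebibliography}{99}

\bibitem{ASW} J.~Aru, A.~Sep\'ulveda, W.~Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. \emph{J. Inst. Math. Jussieu} 18 (2019).

\bibitem{Asa} T.~Asano. Theorems on the partition functions of the Heisenberg ferromagnets. \emph{J. Phys. Soc. Japan} 29 (1970).

\bibitem{ADHLM1} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers, I.~Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.

\bibitem{ADHLM2} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers, I.~Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

\bibitem{BKW} R.~J.~Baxter, S.~B.~Kelland, F.~Y.~Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. \emph{J. Phys. A} 9 (1976).

\bibitem{Che} D.~Chelkak. Ising model and s-embeddings of planar graphs. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

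\bibitem{CDHKS} D.~Chelkak, H.~Duminil-Copin, C.~Hongler, A.~Kemppainen, S.~Smirnov. Convergence of Ising interfaces to Schramm's SLE curves. \emph{C. R. Math.} 352 (2014).

\bibitem{CS} D.~Chelkak, S.~Smirnov. Universality in the 2D Ising model and conformal invariance of fermionic observables. \emph{Invent. Math.} 189 (2012).

\bibitem{Chen} H.-B.~Chen, H.~Duminil-Copin, T.~He, F.~Jacopin, D.~Krachun, I.~Manolescu, J.~Xia. Critical exponents for planar random-cluster model with cluster-weight $q=4$. arXiv:2605.30030.

\bibitem{DC} H.~Duminil-Copin. Lectures on the Ising and Potts models on the hypercubic lattice. arXiv:1707.00520.

\bibitem{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers, I.~Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.

\bibitem{DLM} H.~Duminil-Copin, J.-H.~Li, I.~Manolescu. Universality for the random-cluster model on isoradial graphs. \emph{Electron. J. Probab.} 23 (2018).

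\bibitem{DLQ} H.~Duminil-Copin, M.~Lis, W.~Qian. Conformal invariance of double random currents I: identification of the limit. arXiv:2107.12985.

\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius, V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349 (2017).

\bibitem{DT} H.~Duminil-Copin, V.~Tassion. Renormalization of crossing probabilities in the planar random-cluster model. \emph{Mosc. Math. J.} 20 (2020), arXiv:1901.08294.

\bibitem{GV} I.~M.~Gelfand, N.~Ya.~Vilenkin. \emph{Generalized Functions, Vol.~4}. Academic Press, 1964.

\bibitem{HM} U.~T.~Hansen, I.~Manolescu. Universality of large-scale geometry for critical random-cluster models. arXiv:2611.00425.

\bibitem{KS1} A.~Kemppainen, S.~Smirnov. Conformal invariance of boundary touching loops of FK Ising model. arXiv:1509.08858.

\bibitem{KS2} A.~Kemppainen, S.~Smirnov. Conformal invariance in random cluster models. II. Full scaling limit as a branching SLE. arXiv:1609.08527.

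\bibitem{KS3} A.~Kemppainen, S.~Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45 (2017).

\bibitem{Ken} R.~Kenyon. Dominos and the Gaussian free field. \emph{Ann. Probab.} 29 (2001).

\bibitem{New} C.~M.~Newman. Inequalities for Ising models and field theories which obey the Lee--Yang theorem. \emph{Comm. Math. Phys.} 41 (1975).

\bibitem{OAI1} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI. Gaussian free-field limits of weighted integer Lipschitz heights; The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data. Preprints, 2026, github.com/openai/math.

\bibitem{Qiu} Z.~Qiu. Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$. arXiv:2611.35889.

\bibitem{SS1} O.~Schramm, S.~Sheffield. Harmonic explorer and its convergence to SLE$_4$. \emph{Ann. Probab.} 33 (2005).

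\bibitem{SS2} O.~Schramm, S.~Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).

\bibitem{SSW} O.~Schramm, S.~Sheffield, D.~B.~Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{Smi} S.~Smirnov. Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model. \emph{Ann. of Math.} 172 (2010).

\bibitem{SF} M.~Suzuki, M.~E.~Fisher. Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models. \emph{J. Math. Phys.} 12 (1971).

\bibitem{WP} W.~Werner, E.~Powell. Lecture notes on the Gaussian free field. arXiv:2004.04720.

\end{thebibliography}

\end{document}
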